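\documentclass{birkjour}

\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\II}{{\mathbf 1}}
\newcommand{\Df}{{\mathscr D}}
\newcommand{\Gf}{{\mathscr G}}
\newcommand{\Sf}{{\mathscr S}}
\newcommand{\Vf}{{\mathscr V}}
\newcommand{\Cl}{{\rm Cl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\kin}{\text{kin}}
\newcommand{\dyn}{\text{dyn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Accidental degeneracy]{On accidental degeneracy in the spectra \\ of spinors and forms}
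\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Uhlenbeck showed that the Laplacian of a generic metric on a closed manifold
has simple eigenvalues. For the Dirac operator and the Hodge Laplacian,
analogous statements have been known only in low dimensions, and we give an
example of a degeneracy that no variation of the metric lifts at first order.
We formulate an elliptic version of the {\em dynamical locality} of Fewster
and Verch. It requires that the full response of an eigenspace to metric
perturbations in a small region should detect every invariant bilinear form
in the eigenfunctions. We prove that spinors and forms have this property in
every dimension $n\ge 2$.

It follows that, for a generic metric, the nonzero eigenvalues of both
operators have the least multiplicity that symmetry allows. This holds
within each conformal class, with the conformal factor confined to any given
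open set, and in the presence of any finite group of isometries.
\end{abstract}
\maketitle

\section{Introduction}

We are concerned with the question of when two modes of a field on a compact
space are obliged to have the same frequency. The answer expected by
physicists, and usually associated with Wigner, is that this happens only
for reasons of symmetry. Any other degeneracy should be an accident, which a
small change of the geometry will remove.

For functions, and in the absence of symmetry, this is a theorem of
Uhlenbeck~\cite{Uhl}; see also~\cite{BW,BU}. Much less is known for the other
basic fields. Dahl~\cite{Dahl} proved that the Dirac operator of a generic
metric on a spin three-manifold has simple eigenvalues (over the
quaternions). Enciso and Peralta-Salas~\cite{EPS} proved generic simplicity
for the Hodge Laplacian on three-manifolds. Gier and Hislop~\cite{GH} treated
coexact two-forms in dimension five, where the generic multiplicity is two.
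For functions in the presence of a group of isometries, one expects the
eigenspaces to be irreducible, a question that appears among Yau's
problems~\cite{Yau}. Zelditch~\cite{Zel} proved this for finite Riemannian
covers whose dimension is large compared with the degrees of the irreducible
representations, and torus actions are treated in~\cite{CJLS}. To our
knowledge, the problems for spinors and for forms in general dimension have
remained open.

The results just mentioned rest on the first variation of the eigenvalues,
which is given by the stress-energy tensor of the eigenfunctions. A simple
example shows the limits of that method. Take a flat torus with its periodic
spin structure, whose shortest nonzero wave vectors are $\pm\xi$ only. The
Dirac eigenspace with eigenvalue $\mu=|\xi|$ consists of the spinors
\[
\psi=e^{i\xi\cdot x}s_++e^{-i\xi\cdot x}s_-,\qquad i\xi\cdot s_\pm=\pm\mu s_\pm,
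\]
and has complex dimension $2^{\lfloor n/2\rfloor}$. For $n\ge4$ this is more
than symmetry requires. However, $|\psi|^2$ is constant, and the
stress-energy tensor is
\[
\operatorname{Re}\ip{e_{(j}\cdot\nabla_{k)}\psi}{\psi}=\mu^{-1}\xi_j\xi_k|\psi|^2 .
\]
All normalized eigenspinors therefore have the same stress-energy tensor. By
the variational formula of~\cite{BG}, no perturbation of the metric splits
this eigenvalue at first order.

Our way around the difficulty has a parallel in locally covariant quantum field
theory~\cite{BFV}. Fewster~\cite{Few}, reporting on joint work with
Verch~\cite{FV}, compares two descriptions of the physics in a region. The
{\em kinematic} description consists of the observables formed from the
fields there. The {\em dynamical} description is obtained from the relative
Cauchy evolution, which records the response to local changes of the metric
and has the stress-energy tensor as its first derivative. A theory is
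{\em dynamically local} if the two descriptions agree. This condition rules
out degrees of freedom that are hidden from one of them. Combined with the
Reeh--Schlieder property, it also excludes a preferred choice of state in all
spacetimes.

An accidental degeneracy that survived all perturbations would be just such a
hidden degree of freedom, and we phrase its exclusion as a similar comparison. The place
of the relative Cauchy evolution is taken by the response of an eigenspace,
and that of the Reeh--Schlieder property by unique continuation. The main
work is to prove that the two descriptions agree. For this we use the
response to all orders, and examine its singularities when the perturbations
are concentrated at nearby points. This step is a form of operator product
expansion. It is reminiscent of the fact that the Wick square of a free field
generates all the even observables~\cite{LS}.

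The outcome is Theorem~\ref{thm:generic} and Corollary~\ref{cor:mult}, which
determine the generic multiplicities of the nonzero eigenvalues of the Dirac
operator and the Hodge Laplacian in all dimensions. The case of functions is
the simplest instance, and gives Zelditch's theorem with no restriction on
the dimension or on the finite group.

\section{Eigenvalue problems with symmetry}

Throughout, $M$ is a closed connected manifold of dimension $n\ge2$, and
$\Gamma$ is a finite group, possibly trivial, acting effectively on $M$. All
metrics and conformal factors are smooth and $\Gamma$-invariant. Fix a metric
$g$. Each of our eigenvalue problems, posed for the metric $e^{2u}g$, can be
written
\begin{equation}\label{eq:problem}
\Df\Psi=\mu\, e^{uv}\Psi,\qquad \mu>0 .
\end{equation}
Here $\Df$ is a self-adjoint first order operator, built from $g$, on a real
Euclidean vector bundle $V$, and $v$ is a parallel symmetric endomorphism of
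$V$. Each problem also has a finite {\em symmetry group} $\Gf$ of orthogonal
automorphisms of $V$, which covers $\Gamma$ and commutes with $\Df$ and $v$.

\begin{example}[Spinors]\label{ex:spinors}
Suppose that $M$ is spin, and that $\Gamma$ preserves the orientation and the
spin structure. To treat all dimensions together we use the Clifford-linear
Dirac operator~\cite[II.7]{LM}. Thus $V$ is associated with the left action
of ${\rm Spin}(n)$ on the real Clifford algebra $\Cl_n$, in which $e_j^2=-1$,
and $\Df=\sum_j e_j\nabla_j$. By conformal covariance~\cite{Hit}, the
eigenvalue problem for $e^{2u}g$ is~\eqref{eq:problem} with $v=\II$. The
group $\Gf$ is generated by the lifts of $\Gamma$ and by the right
multiplications by $e_1,\dots,e_n$. The grading of $\Cl_n$ anticommutes with
$\Df$, so nothing is lost by taking $\mu>0$.
\end{example}

\begin{example}[Forms]\label{ex:forms}
For $0\le p\le (n-1)/2$, let $V_p=\Lambda^p\oplus\Lambda^{p+1}$ and put
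\[
\Df(\alpha,\beta)=(\delta\beta,d\alpha),\qquad
v(\alpha,\beta)=\big((n-2p)\alpha,\,-(n-2p-2)\beta\big).
\]
Eliminating $\beta$ from~\eqref{eq:problem} gives
$\delta(e^{(n-2p-2)u}d\alpha)=\mu^2e^{(n-2p)u}\alpha$. This says exactly that
$\alpha$ is a coexact eigenform of the Hodge Laplacian of $e^{2u}g$, with
eigenvalue $\mu^2$.

We take $V=\bigoplus_pV_p$. If $n=2p+1$, the last summand will be called
{\em self-dual}; we omit it when $M$ is not orientable. It has the additional
symmetry
\[
J(\alpha,\beta)=\big({*\beta},(-1)^{p+1}{*\alpha}\big),\qquad J^2=(-1)^{p+1},
\]
which we extend by the identity to the other summands. The group $\Gf$ is
generated by $\Gamma$, the changes of sign of individual summands, and $J$
(if present).
\end{example}

Let $\mu>0$ be an eigenvalue at $u=0$. We write $E$ for its eigenspace,
$\Psi_1,\dots,\Psi_N$ for an orthonormal basis of $E$, and $\Pi$ for the
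orthogonal projection onto $E$. Two analytic facts will be needed.

First, the elements of $E$ satisfy a second order equation of Laplace type.
By Aronszajn's theorem~\cite{Aro}, a nonzero element of $E$ vanishes to finite
order at every point. In particular, the $\Psi_i$ are linearly independent on
every nonempty open set.

The second concerns the reduced resolvent
\[
R_z=(\Df-\mu-z)^{-1}(\II-\Pi),\qquad R=R_0,
\]
which is analytic for small $z$. For spinors it is a classical
pseudodifferential operator of order $-1$. For forms, let $G$ be the reduced
resolvent of the Hodge Laplacian at $\mu^2$. Multiplying out, one finds that
on $V_p$
\begin{equation}\label{eq:blocks}
R=\begin{pmatrix}\mu G-\mu^{-1}d\delta G&\delta G\\ dG&\mu G-\mu^{-1}\delta dG\end{pmatrix}
\end{equation}
modulo a smoothing operator, so $R$ is classical of order $0$. In both cases
the kernel $R(x,x')$ is smooth off the diagonal, and its leading singularity
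is determined by the principal symbol~\cite[Ch.~7]{Tay}.

To describe the singularity, let $B$ be a small ball that is disjoint from
$\gamma B$ for all $\gamma\neq1$ in $\Gamma$. Every nonempty open set contains
such a ball. We trivialize $V$ over $B$ by an orthonormal frame, and write
$x+y$ for the point with normal coordinates $y\in\RR^n$ about $x\in B$. Then,
for $y\neq y'$,
\begin{equation}\label{eq:short}
R(x+\eps y,x+\eps y')=\eps^{-\nu}\big(K(y-y')+o(1)\big)\qquad(\eps\to0^+),
\end{equation}
where $K$ is obtained by differentiating the Newtonian potential. With
$\omega$ the area of the unit sphere,
\begin{align}
\nu&=n-1, & K(y)&=-\frac{y}{\omega|y|^n} &&\text{for spinors},\label{eq:Kspin}\\
\nu&=n, & K(y)&=\frac{k_p(y)\oplus(-k_{p+1}(y))}{\mu\omega|y|^{n+2}} &&\text{on }V_p.\label{eq:Kform}
\end{align}
In~\eqref{eq:Kspin}, $y$ acts by Clifford multiplication. In~\eqref{eq:Kform},
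\[
k_q(y)=n\,y\wedge\iota_y-q|y|^2\qquad\text{on }\Lambda^q\RR^n .
\]
The $z$-derivatives of $R_z$ at $z=0$ are multiples of powers of $R$. They
obey~\eqref{eq:short} with the same $\nu$ and with other, possibly vanishing,
functions $K$, again independent of $x$.

\section{The response to a conformal perturbation}

We now construct the counterpart of the relative Cauchy evolution, by the
usual Feshbach--Schur reduction. For small $u$ and $z$, put
$W=(\mu+z)(e^{uv}-\II)$. The equation $\Df\Psi=(\mu+z)e^{uv}\Psi$ is
equivalent to the pair
\[
\Psi=(\II-R_zW)^{-1}\Pi\Psi,\qquad z\Pi\Psi+\Pi W\Psi=0 .
\]
Its solutions therefore correspond bijectively to the kernel of the symmetric
operator
\begin{equation}\label{eq:F}
F(u,z)=z\II+\sum_{j\ge0}\Pi W(R_zW)^j\Pi
\end{equation}
on $E$. The series converges for $z$ and $\sup|u|$ small, and $F$ commutes
with $\Gf$. As $F(0,z)=z\II$, the equation $\tr F(u,z)=0$ has a unique small
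solution $z(u)$, which is analytic in $u$.

\begin{definition}
The {\em response} of $E$ to the perturbation $u$ is the traceless operator
$\rho[u]=F(u,z(u))$.
\end{definition}

Suppose that $\mu$ is not split by $u$, so that the perturbed problem has an
eigenvalue $\mu+z$ near $\mu$ of multiplicity $\dim E$. Then $F(u,z)=0$. Hence
$z=z(u)$ and $\rho[u]=0$.

The Taylor coefficients of $\rho$ have a convenient form when the
perturbations are disjointly supported. Take $u_1,\dots,u_r\in C_0^\infty(B)$
with disjoint supports, extend them to invariant functions on $M$, and put
$u=\sum_at_au_a$. For nonempty $S\subset\{1,\dots,r\}$, let $F_S$, $z_S$ and
$\rho_S$ be the coefficients of $\prod_{a\in S}t_a$ in $F(u,z)$, $z(u)$ and
$\rho[u]$. By~\eqref{eq:F}, $F_S$ is the integral of
$\prod_{a\in S}u_a(x_a)$ against a smooth function of distinct points
$x_a\in B$. We denote this function by the same symbol. With $s=|S|$, its
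matrix elements are
\begin{equation}\label{eq:chains}
(\mu+z)^{s}\sum\ip{\Psi_i(w_1)}{vR_z(w_1,w_2)v\cdots vR_z(w_{s-1},w_s)v\Psi_j(w_s)} .
\end{equation}
The sum runs over the {\em chains} $(w_1,\dots,w_s)$ that contain exactly one
point from each orbit $\Gamma x_a$, $a\in S$, in any order.

The chain rule gives
\begin{equation}\label{eq:rhoS}
\rho_S=z_S\II+F_S+\sum(\partial_z^jF_{S_0})\,z_{S_1}\cdots z_{S_j},
\end{equation}
with $F$ and its derivatives evaluated at $z=0$. Here the sum is over the
nonempty proper subsets $S_0\subset S$ and the partitions
$\{S_1,\dots,S_j\}$ of $S\setminus S_0$. Since $\tr\rho_S=0$, the trace
of~\eqref{eq:rhoS} determines $z_S$ recursively. Thus $z_S$ and $\rho_S$ are
also given by smooth functions of distinct points, and~\eqref{eq:rhoS} holds
pointwise for these functions.

\section{Local bilinears from the response}

Let $O\subset M$ be a nonempty invariant open set. Kinematically, the
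quantities that can be measured in $O$ are the bilinear forms
\[
(\Psi,\Psi')\mapsto\iint\ip{\Psi(x)}{f(x,x')\Psi'(x')}
\]
with $f$ supported in $O\times O$. By unique continuation, every bilinear form
on $E$ arises in this way. We discard the multiples of the inner product,
which do not distinguish between eigenfunctions, and keep only what is
invariant. This leaves the space $\Sf^\kin$ of all traceless symmetric
operators on $E$ that commute with $\Gf$. It vanishes precisely when $E$ is an
irreducible real representation of $\Gf$.

For the dynamical description, let $\Sf^\dyn(O)\subset\Sf^\kin$ be the span of
all Taylor coefficients of $\rho[\sum_at_au_a]$ at $t=0$, for invariant
functions $u_a\in C_0^\infty(O)$.

\begin{definition}
The eigenspace $E$ is {\em dynamically local} if $\Sf^\dyn(O)=\Sf^\kin$ for
every nonempty invariant open set $O$.
\end{definition}

Call $Q\in\Sf^\kin$ {\em invisible} in $O$ if it is orthogonal to
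$\Sf^\dyn(O)$ under the trace pairing. Dynamical locality says that only
$Q=0$ is invisible. We study $Q$ through its integral kernel
\[
\kappa(x',x)=\sum_{i,j}Q_{ij}\,\Psi_i(x')\Psi_j(x)^T,\qquad
\kappa(x',x)^T=\kappa(x,x') .
\]

When several perturbations are brought together they act as a single
perturbation, which need no longer be a multiple of $v$. For distinct
$y_1,\dots,y_r\in\RR^n$, define the {\em vertex}
\begin{equation}\label{eq:vertex}
A(y_1,\dots,y_r)=\sum_{\pi}vK(y_{\pi1}-y_{\pi2})v\cdots vK(y_{\pi(r-1)}-y_{\pi r})v,
\end{equation}
summed over all permutations, with $A(y_1)=v$. Vertices are symmetric
matrices, because $K(y)^T=K(-y)$. Let $\Vf$ be their linear span, taken over
all $r\ge1$.

\begin{prop}\label{prop:clusters}
Suppose that $Q$ is invisible in $O$, and choose $B\subset O$. For all
$A,A'\in\Vf$ and $x\in B$:
\begin{enumerate}
\item[(a)] $\tr\big(\kappa(x,x)A\big)=0$;
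\item[(b)] the function $x'\mapsto\tr\big(\kappa(x',x)A\,R(x,x')A'\big)$ on
$B\setminus\{x\}$ extends smoothly to $B$.
\end{enumerate}
\end{prop}
\begin{proof}
By linearity we may suppose that $A$ and $A'$ are vertices, with
configurations $(y_a)_{a\in C}$ and $(y_a)_{a\in C'}$ indexed by disjoint sets
$C$ and $C'$. Fix $x'\neq x$ in $B$. Put $x_a=x+\eps y_a$ for $a\in C$ and
$x_a=x'+\eps y_a$ for $a\in C'$. We call $C$ and $C'$ the clusters.
Invisibility gives $\tr(Q\rho_S)=0$, pointwise, for every nonempty
$S\subset C\cup C'$.

Let $\ell(S)$ be $|S|$ minus the number of clusters that meet $S$. A link of a
chain in~\eqref{eq:chains} is $O(\eps^{-\nu})$ if its ends lie in the same
image of the same cluster, and is bounded otherwise. A chain has at most
$\ell(S)$ links of the first kind. So $F_S$ and its $z$-derivatives are
$O(\eps^{-\nu\ell(S)})$. For any partition of $S$ we have
$\sum_i\ell(S_i)\le\ell(S)$, with equality only if no cluster is divided
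between different parts. By induction, the trace of~\eqref{eq:rhoS} shows that
$z_S=O(\eps^{-\nu\ell(S)})$ as well.

Take $S=C$, multiply~\eqref{eq:rhoS} by $\eps^{\nu\ell(C)}$, and let
$\eps\to0$. The last sum disappears. The surviving chains in $F_C$ are those
lying in a single image of the cluster, and by~\eqref{eq:short} they add up to
the vertex $A$ at that image. As $Q$ is traceless and invariant, the limit of
$\tr(Q\rho_C)=0$ is
\[
|\Gamma|\,\mu^{|C|}\tr\big(\kappa(x,x)A\big)=0,
\]
which is (a). The same computation shows that $\eps^{\nu\ell(C)}\partial_zF_C$
and $\eps^{\nu\ell(C)}z_C$ have limits. These are sums of bilinear expressions
in the $\Psi_i(\gamma x)$, and so are smooth functions of $x\in B$. The same
holds for $C'$ and $x'$.

Now take $S=C\cup C'$ and multiply by $\eps^{\nu\ell(S)}$. The term $z_S\II$
is annihilated by the pairing with $Q$. In the last sum
of~\eqref{eq:rhoS}, only
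\[
(\partial_zF_C)z_{C'}+(\partial_zF_{C'})z_C
\]
survives, and its limit is smooth on all of $B\times B$. The surviving chains
in $F_S$ run through one image of one cluster and then through one image of
the other. The two orders contribute equally, since $Q$ is symmetric. Using
invariance to move the first cluster into $B$, we find that
$\eps^{\nu\ell(S)}\tr(QF_S)$ tends to
\[
2|\Gamma|\,\mu^{|S|}\sum_{\gamma\in\Gamma}
\tr\big(\kappa(\gamma x',x)A\,R(x,\gamma x')A'\big),
\]
where the frame on $\gamma B$ is transported from $B$. This sum is therefore
the restriction of a smooth function on $B\times B$. The terms with
$\gamma\ne1$ are smooth, because $\gamma B$ is disjoint from $B$. This proves
(b).
\end{proof}

Part (b) is strong because $R$ is singular, so that smoothness constrains
$\kappa$ to all orders at the diagonal. We will use it through the following
observation.

\begin{lem}\label{lem:poly}
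Let $f$ be smooth near $0\in\RR^n$. Suppose that
$\eps^{-s}f(\eps y)\to L(y)/|y|^{k}$ for each $y\neq0$, where $s$ and $k\ge1$
are integers and $L$ is a polynomial. Then $|y|^2$ divides $L$.
\end{lem}
\begin{proof}
By Taylor's theorem the limit is a polynomial, which is zero if $s<0$. If $k$
is even, the claim follows at once. If $k$ is odd then $L=0$, because $|y|$ is
not a rational function.
\end{proof}

We also recall that $|y|^2$ is prime in $\RR[y_1,\dots,y_n]$ for $n\ge2$, and
that it divides no nonzero harmonic polynomial.

\section{Generic irreducibility}

The following theorem will be proved in Sects.~\ref{sect:spinors}
and~\ref{sect:forms}.

\begin{thm}\label{thm:dynloc}
In Examples~\ref{ex:spinors} and~\ref{ex:forms}, for every invariant metric,
every eigenspace with $\mu>0$ is dynamically local.
\end{thm}

Our main result follows quickly.

\begin{thm}\label{thm:generic}
Let $X$ be either the space of all invariant metrics on $M$, or the space
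\[
\{e^{2u}g_0:\ u\text{ invariant},\ u=0\text{ outside }O\}
\]
for a given invariant metric $g_0$ and nonempty invariant open set $O$. Give
$X$ the $C^\infty$ topology. In each of Examples~\ref{ex:spinors}
and~\ref{ex:forms}, there is a residual set of metrics in $X$ for which every
eigenspace with $\mu>0$ is an irreducible real representation of $\Gf$.
\end{thm}
\begin{proof}
Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues, repeated according to
multiplicity, of $\Df^2$ for spinors, or of the Hodge Laplacian on the coexact
forms of the degrees under consideration. They are continuous functions on the
Baire space $X$. The multiplicity of $\lambda_j$ is therefore an upper
semicontinuous function with values in the positive integers. Such a function
is locally constant on an open dense set, as one sees by minimizing it over
any nonempty open set. Let $X_0$ be the intersection of these sets over all
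$j$.

Take $g\in X_0$ and an eigenvalue $\mu>0$. Then $\mu^2=\lambda_j$ for some
$j$, and the multiplicity of $\lambda_j$ is twice that of $\mu$ for spinors,
and equal to it for forms. So $\mu$ is not split by any sufficiently small
perturbation supported in $O$ (take $O=M$ in the first case). Hence the
response vanishes for these perturbations, and $\Sf^\dyn(O)=0$. By
Theorem~\ref{thm:dynloc}, $\Sf^\kin=0$, so $E$ is irreducible.
\end{proof}

In more familiar terms, we have the following.

\begin{cor}\label{cor:mult}
For a generic metric in either of the spaces $X$:
\begin{enumerate}
\item[(a)] If $M$ is spin and $\Gamma$ is trivial, every nonzero eigenvalue of
the Dirac operator on complex spinors has multiplicity $2$ when
$n\equiv2,3,4\pmod 8$, and multiplicity $1$ otherwise. When
$n\equiv3\pmod4$, no two nonzero eigenvalues are negatives of one another.
\item[(b)] If $M$ is oriented and $\Gamma$ is trivial, the eigenvalues of the
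Hodge Laplacian on coexact $p$-forms, $0\le p\le(n-1)/2$, are simple, except
that they are double when $n=2p+1$ with $p$ even. No eigenvalue occurs in two
of these degrees.
\item[(c)] For any $\Gamma$ and any $p<(n-1)/2$, the real eigenspaces of the
Hodge Laplacian on coexact $p$-forms are irreducible representations of
$\Gamma$. In particular, this holds for the Laplacian on functions.
\end{enumerate}
\end{cor}
\begin{proof}
For (a), $E$ is an irreducible right $\Cl_n$-module. If $n\not\equiv3\pmod4$,
then $\Cl_n$ is a matrix algebra over $\KK=\RR$, $\CC$ or $\HH$. The operator
$\Df$ is then a sum of copies of the Dirac operator on the irreducible real
spinor bundle, and irreducibility of $E$ means that the eigenspace of the
latter has dimension one over $\KK$. If $n\equiv3\pmod4$, then $\Cl_n$ is a
sum of two matrix algebras, which give the Dirac operator and its negative.
Irreducibility means that exactly one of them has the eigenvalue $\mu$, again
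with dimension one over $\KK$.

We have $\KK=\HH$ precisely for $n\equiv2,3,4\pmod8$. The complex spinor
bundle is the real one if $\KK=\CC$ or $\HH$, and is its complexification if
$\KK=\RR$~\cite[I.4--5]{LM}. This gives (a).

For (b) and (c), the changes of sign force $E$ to lie in a single summand
$V_p$. There it is irreducible under $\Gamma$, together with $J$ in the
self-dual case, and $J^2=(-1)^{p+1}$.
\end{proof}

The operators $d$ and $*$ identify the remaining nonzero eigenspaces of the
Hodge Laplacian with those in (b). So (b) determines the generic
multiplicities in all degrees.

\section{Example: the Dirac operator}\label{sect:spinors}

We identify $\Cl_n$ with its action by left multiplication. A product of $r$
distinct generators satisfies
$(e_{j_1}\cdots e_{j_r})^T=(-1)^{r(r+1)/2}e_{j_1}\cdots e_{j_r}$. The
symmetric elements are therefore spanned by those of degree
$r\equiv0,3\pmod4$. A single conformal perturbation sees only degree zero, but
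clusters see all the rest.

\begin{lem}\label{lem:clifford}
For spinors, $\Vf$ is the space of all symmetric elements of $\Cl_n$.
\end{lem}
\begin{proof}
Let $1\le r\le n$ with $r\equiv0,3\pmod4$. Let $y_0,\dots,y_r$ be the corners
of a nondegenerate simplex in a given $r$-plane, and put
$w_{ab}=|y_a-y_b|^{-n}$. By~\eqref{eq:Kspin}, the vertex $A(y_0,\dots,y_r)$ is
a symmetric element of degree at most $r$. The exterior product of the
successive differences $y_a-y_{a+1}$ is alternating in the points. So the part
of degree $r$ is a nonzero constant times
\[
\Big(\sum_\pi\sgn(\pi)\,w_{\pi0,\pi1}\cdots w_{\pi(r-1),\pi r}\Big)\,
(y_0-y_1)\wedge\cdots\wedge(y_{r-1}-y_r).
\]
Regard the bracket as a polynomial in the variables $w_{ab}$, $a<b$. Each
monomial comes from exactly two orderings, one the reverse of the other.
Reversal has sign $(-1)^{r(r+1)/2}=1$, so the polynomial is not zero. The edge
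lengths of nondegenerate $r$-simplices fill an open set, and hence the bracket
is nonzero for some simplex.

Thus $\Vf$ contains the volume element of every $r$-plane, modulo symmetric
elements of lower degree. Since $\II=v\in\Vf$, the result follows by induction
on $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dynloc} for spinors]
Suppose that $Q\ne0$ is invisible in $O$. As $Q$ commutes with right
multiplications, $\kappa$ takes values in $\Cl_n$ on $B\times B$. By unique
continuation, $\kappa$ does not vanish identically there, and for some
$x\in B$ the function $\kappa(\cdot,x)$ vanishes to finite order at $x$.
Choose $x\in B$ so that this order $m$ is as small as possible, and write
\[
\kappa(x+y,x)=P(y)+O(|y|^{m+1}),
\]
with $P\neq0$ homogeneous of degree $m$. The matrix $\kappa(x,x)$ is
symmetric, so it vanishes by Proposition~\ref{prop:clusters}(a) and
Lemma~\ref{lem:clifford}. Hence $m\ge1$.

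The polynomial $P$ has two properties. The leading term of the Dirac equation
for $\kappa(\cdot,x)$ is
\[
\partial P=0,\qquad\text{where }\partial=\sum_je_j\frac{\partial}{\partial y_j} .
\]
Further, by minimality of $m$, $\kappa$ vanishes to order at least $m$ all
along the diagonal, with a leading term that depends continuously on the base
point. The relation $\kappa(x',x)^T=\kappa(x,x')$ then gives
\[
P(y)^T=P(-y)=(-1)^mP(y).
\]

Apply Proposition~\ref{prop:clusters}(b) with $A'=\II$ and any symmetric
$A\in\Cl_n$. By~\eqref{eq:Kspin}, the leading term of the resulting smooth
function is $\tr(A\,yP(y))/(\omega|y|^n)$. By Lemma~\ref{lem:poly}, $|y|^2$
divides $\tr(A\,yP)$. But $P$ is harmonic, and the Euclidean Laplacian of $yP$
is $2\partial P=0$. So $\tr(A\,yP)=0$ for every symmetric $A$. In other words
$yP$ is skew, which means that
\[
yP=P^Ty=(-1)^mPy .
\]
Now apply $\partial$ to both sides. Using $e_jy+ye_j=-2y_j$ and Euler's
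identity on the left, we obtain
\[
-(n+2m)P=(-1)^m\sum_{j=1}^ne_jPe_j .
\]
Each $e_j$ is orthogonal, so the right-hand side has norm at most $n|P|$ at
every $y$. Since $m\ge1$, this forces $P=0$, a contradiction.
\end{proof}

\section{Example: differential forms}\label{sect:forms}

For forms it is enough to use vertices that commute with one another. Write
$[e]$ for the orthogonal projection onto the line spanned by a unit form $e$.

\begin{lem}\label{lem:projections}
Let $e\in\Lambda^p\RR^n$ be a decomposable unit form, where $V_p$ is one of
the summands of $V$. Then $\Vf$ contains a matrix $A_e$ that preserves each
summand, vanishes on $V_q$ for $q>p$, and acts on $V_p$ as $[e]\oplus0$, or as
$[e]\oplus[*e]$ if $V_p$ is self-dual.
\end{lem}
\begin{proof}
Choose an orthonormal basis $e_1,\dots,e_n$ so that $e=\pm e_I$ is one of the
associated basic forms, with $|I|=p$. Given a vertex $A$, add one more point
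$se_j$ to its configuration, multiply by $s^n$, and let $s\to\infty$. Only
the orderings in~\eqref{eq:vertex} with the new point at one end survive. As
$\Vf$ is finite-dimensional, it is closed, and we conclude that
\[
vK(e_j)A+AK(e_j)v\in\Vf\qquad\text{for all }A\in\Vf .
\]
The matrices $v$ and $a_j=\mu\omega\,vK(e_j)$ are all diagonal on basic forms.
So $\Vf$ contains $v\,h(a_1,\dots,a_n)$ for every real polynomial $h$. In
particular, it contains the product of $v$ with any joint spectral projection
of the $a_j$.

By~\eqref{eq:Kform}, on a basic form $e_L$ of degree $q$, in whichever summand
it occurs,
\[
a_je_L=\begin{cases}(n-2q)(n-q)\,e_L& j\in L,\\ -(n-2q)q\,e_L& j\notin L.\end{cases}
\]
If $q<n/2$, the set of $j$ for which this eigenvalue is positive is $L$. If
$q=n/2$, then $ve_L=0$. The only other possibility is $q=(n+1)/2$, in the
self-dual summand. There $v=1$, and $e_L$ has the same joint eigenvalue as
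$*e_L$.

Among the basic forms not annihilated by $v$, the joint eigenvalue of $e_I$ is
therefore shared only by $e_I$ in $V_p$, by $e_I$ in $V_{p-1}$, and by $*e_I$
in $V_p$ if that summand is self-dual. We take $A_e$ to be $v/(n-2p)$ times
the corresponding spectral projection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dynloc} for forms]
Suppose that $Q\neq0$ is invisible in $O$. Both $Q$ and $R$ preserve the
summands of $V$. Let $V_p$ be the first summand on which $Q$ is nonzero. We
write the blocks of $\kappa$ and $R$ on $V_p$ as $\kappa^{\alpha\alpha}$,
$R^{\alpha\beta}$, and so on.

An eigenvector in $V_p$ is determined by its component $\alpha$, which is an
eigenform of the Hodge Laplacian. By unique continuation there is an $x\in B$
at which $\kappa^{\alpha\alpha}(\cdot,x)$ vanishes to finite order $m\ge0$.
Thus
\[
\kappa^{\alpha\alpha}(x+y,x)=P(y)+O(|y|^{m+1}),
\]
with $P\ne0$ homogeneous of degree $m$. The leading term of the eigenvalue
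equation shows that the entries of $P$ are harmonic.

Apply Proposition~\ref{prop:clusters}(b) with $A=A_e$ and $A'=A_{e'}$. Only
the summand $V_p$ contributes. If it is not self-dual, we learn that
\begin{equation}\label{eq:smooth}
\ip{e'}{\kappa^{\alpha\alpha}(x+y,x)e}\,\ip{e}{R^{\alpha\alpha}(x,x+y)e'}
\end{equation}
extends smoothly to $y=0$. If it is self-dual, conjugation by $J$ fixes
$\kappa$ and $R$ and exchanges the two parts of $A_e$ and of $A_{e'}$. The
trace is then twice the sum of~\eqref{eq:smooth} and
\begin{equation}\label{eq:extra}
\ip{*e'}{\kappa^{\beta\alpha}(x+y,x)e}\,\ip{e}{R^{\alpha\beta}(x,x+y){*e'}},
\end{equation}
and it is this sum that is smooth.

Suppose first that $p=0$, so that the summand is not self-dual. Then
$R^{\alpha\alpha}=\mu G$ modulo a smooth kernel. For $n\ge3$, the leading term
of~\eqref{eq:smooth} is a nonzero multiple of $P(y)/|y|^{n-2}$. By
Lemma~\ref{lem:poly}, $|y|^2$ divides the harmonic polynomial $P$, which is
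impossible. For $n=2$, the leading term is a nonzero multiple of
$P(y)\log|y|$. This is impossible for a smooth function, as one sees on a ray
where $P\neq0$.

Now let $p\ge1$, and consider the harmonic polynomials
\[
P_{e,e'}(y)=\ip{e'}{P(y)e},\qquad k_{e,e'}(y)=\ip{e}{k_p(y)e'} .
\]
The second is harmonic because the Euclidean Laplacian of $y\wedge\iota_y$ on
$\Lambda^p$ is $2p$. The first is nonzero for some $(e,e')$, because
decomposable forms span $\Lambda^p$. The second is nonzero for $e=e'$, because
$0<p<n$. Both depend analytically on $(e,e')$, which ranges over a product of
two oriented Grassmannians. That manifold is connected, so we may choose
$(e,e')$ to make both polynomials nonzero.

By~\eqref{eq:Kform}, the leading term of~\eqref{eq:smooth} has degree $m-n$
and is a nonzero multiple of $P_{e,e'}k_{e,e'}/|y|^{n+2}$.
In~\eqref{eq:extra}, we have
$\kappa^{\beta\alpha}(\cdot,x)=\mu^{-1}d\kappa^{\alpha\alpha}(\cdot,x)$, which
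vanishes to order at least $m-1$. By~\eqref{eq:blocks}, the leading term of
$R^{\alpha\beta}$ is a linear function of $y$ divided by $|y|^n$.
So~\eqref{eq:extra} contributes no term of degree below $m-n$, and in that
degree it contributes a polynomial (possibly zero) divided by $|y|^n$.

In either case our smooth function has, up to a nonzero constant, a leading
term
\[
\frac{P_{e,e'}(y)\,k_{e,e'}(y)+|y|^2b(y)}{|y|^{n+2}}
\]
with $b$ a polynomial. By Lemma~\ref{lem:poly}, $|y|^2$ divides
$P_{e,e'}k_{e,e'}$. Being prime, it divides one of these nonzero harmonic
polynomials. This contradiction completes the proof.
\end{proof}

\section{Summary and outlook}

We have shown that, for spinors and forms on a closed manifold of any
dimension $n\ge2$, the response to conformal perturbations in an arbitrarily
small region detects every invariant bilinear in the eigenfunctions.
Consequently, the only degeneracies of nonzero eigenvalues that persist under
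perturbation are those due to symmetry. In physical terms, the Dirac, Maxwell
and higher form fields on a generic ultrastatic spacetime with compact spatial
sections have no accidental degeneracy among their nonzero frequencies. The
flat torus shows that the stress-energy tensor alone does not always reveal
this. For spinors, our proof uses the response only up to order $n+2$.

Several matters are not settled here. We have said nothing about the
eigenvalue zero, whose multiplicity is unchanged by conformal perturbations.
For forms it is topological, and for spinors its generic value was found
in~\cite{ADH}. We have also assumed that the group of isometries is finite.
For a continuous group, an invariant perturbation cannot be concentrated at a
point, and the vertices would have to be computed on the space of orbits.
Finally, our method shows that accidental degeneracies are exceptional, but it
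does not find the codimension of the set of metrics at which they occur. That
would require control of the image of the response, and not only of its linear
span.

\end{document}
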